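\documentclass{amsproc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cyc}{\underset{XYZ}{\mathfrak{S}}}
\newcommand{\la}{\langle}
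\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Connections with parallel skew torsion]{Local classification of Lorentzian and Riemannian connections with parallel skew torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local structure of all Lorentzian and Riemannian manifolds carrying a metric connection with parallel skew-symmetric torsion, with no assumption on the holonomy or the curvature. Each of them is obtained from a product by one explicit twist. A factor of the product either has Levi-Civita parallel torsion of one of three elementary kinds, or is a nearly K\"ahler $6$-manifold, a nearly parallel $G_2$-manifold, or a bundle with naturally reductive fibres over a product of quaternion-K\"ahler manifolds. We also prove that in both signatures every Berger algebra with an invariant skew torsion is the holonomy algebra of such a connection.

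\medskip
{\bf Keywords}: Lorentzian manifold; parallel skew-symmetric torsion; holonomy; naturally reductive space; quaternion-K\"ahler manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Naturally reductive spaces, Sasakian manifolds, nearly K\"ahler manifolds and nearly parallel $G_2$-manifolds all carry a metric connection whose torsion is a parallel 3-form. It is a basic problem to find all manifolds with such a connection. In the Riemannian signature Cleyton and Swann \cite{CS} treated the case of irreducible holonomy, and their result was completed in \cite{MS24}. Reducible holonomy does not force a product structure. Cleyton, Moroianu and Semmelmann \cite{CMS} showed that the manifold instead fibres locally over a so-called geometry with parallel curvature, and they obtained a classification when the holonomy acts trivially on the vertical space. Classifications are also known under other additional hypotheses: for nearly K\"ahler manifolds \cite{Nagy}, for connections preserving a $G_2$-structure \cite{MSem}, and for closed torsion \cite{MS26}. See \cite{BP,Ni} for related results in Hermitian geometry and \cite{Storm1} for the structure of naturally reductive spaces. To our knowledge, the general case has remained open.

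The Lorentzian signature, which is the one arising in supergravity, was studied by Ernst and Galaev \cite{EG}. They found the form that the holonomy algebra, the torsion and the curvature must have at a point, in terms of Riemannian Berger algebras with torsion. They gave examples for some of these forms, and they reduced Lorentzian naturally reductive spaces to Riemannian ones. This leaves three questions. What are the metrics when the curvature is not parallel? What are the Riemannian objects entering the description? Which of the algebraic possibilities occur?

We answer all three. Section \ref{SecTwist} describes a reversible operation, the twist, which changes the curvature only by a parallel tensor. Section \ref{SecBundle} constructs bundles over products of quaternion-K\"ahler manifolds from metric Lie algebras. In Section \ref{SecRiem} we classify the Riemannian geometries. The idea is to decompose the tangent space under the ideal of the holonomy algebra generated by $\nabla R$. Berger's list applies to this ideal, as in the irreducible case \cite{CS}, and the remaining part of the curvature is parallel and defines a Lie algebra. In Section \ref{SecLor} we show that a Lorentzian geometry is a twist of the product of a Riemannian geometry and a Lorentzian one with Levi-Civita parallel torsion. The two results are combined in Theorem~\ref{ThMain} of Section \ref{SecSum}. In Section \ref{SecReal} we prove that the necessary condition on the holonomy algebra given in \cite[Proposition 1]{EG}, together with the invariance of the torsion, is sufficient (Theorem~\ref{ThReal}).

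The results are local and hold near every point. The classical building blocks, such as K\"ahler, quaternion-K\"ahler or nearly K\"ahler metrics, depend on arbitrary functions. They are taken as given, as are metric Lie algebras.

\section{Preliminaries}\label{SecPrel}

Let $(V,\la\cdot,\cdot\ra)$ be a Euclidean or a Minkowski space; a negative definite line counts as a Minkowski space. We identify forms with multivectors, and $\wedge^2V$ with $\so(V)$, by
$$\la A,X\wedge Y\ra=A(X,Y)=\la AX,Y\ra,\qquad (X\wedge Y)Z=\la X,Z\ra Y-\la Y,Z\ra X.$$
For $T\in\wedge^3V$ we write $T(X,Y,Z)=\la T(X,Y),Z\ra=\la T_XY,Z\ra$. The component of $T$ in $\wedge^3U$, where $U\subset V$ is non-degenerate, is denoted by $T^U$. The expression
$$\Sigma_T(X,Y,Z,W)=\cyc\,T(T(X,Y),Z,W)$$
is a 4-form, equal to $\frac12\sum_i\la e_i,e_i\ra\,T_{e_i}\wedge T_{e_i}$ for an orthonormal basis $e_i$. For $A\in\so(V)$ and $v\in V$ we have
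\begin{equation}\label{AT}
(A\cdot T)(X,Y,Z)=\cyc\,A(T(X,Y),Z),\qquad T_v\cdot T=\Sigma_T(\cdot,\cdot,\cdot,v).
\end{equation}
For a subalgebra $\g\subset\so(V)$, let $\R^T(\g)$ be the set of linear maps $R:\wedge^2V\to\g$ satisfying the Bianchi identity
\begin{equation}\label{Bianchi}
\cyc\,R(X,Y)Z=\cyc\,T(T(X,Y),Z).
\end{equation}
It is empty or an affine space over $\R(\g)=\R^0(\g)$. We call $(\g,T)$ a \emph{Berger pair} if $\g\cdot T=0$, the set $\R^T(\g)$ is non-empty, and the images of its elements span $\g$. For $T=0$ this is the notion of a Berger algebra. The pair $(\g,T)$ is \emph{decomposable} if $\g$ preserves a non-trivial orthogonal decomposition $V=V_1\oplus V_2$ with $T=T^{V_1}+T^{V_2}$. The following facts are well known.

\begin{lem}\label{LemBasic}
Let $\g\cdot T=0$ and $R\in\R^T(\g)$.
\begin{itemize}
\item[(a)] $R$ is symmetric, i.e., $R\in\Sym^2\g$. Hence $R$ vanishes on $\g^\perp\subset\wedge^2V$, and it is annihilated by each element of $\so(V)$ commuting with $\g$.
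\item[(b)] $\cyc\,R(T(X,Y),Z)=0$.
\item[(c)] If $\g v=0$, then $T_v$ annihilates $T$ and commutes with $\g$.
\item[(d)] If $(\g,T)$ is decomposable as above, then $R=R_1+R_2$, where $R_i:\wedge^2V_i\to\g\cap\so(V_i)$.
\end{itemize}
\end{lem}

\begin{proof}
The tensor $R-\frac13\Sigma_T$ satisfies the ordinary Bianchi identity, which gives (a). By (a) and \eqref{AT}, the scalar product of the sum in (b) with a bivector $\xi$ is $(R(\xi)\cdot T)(X,Y,Z)=0$. Statement (c) follows from \eqref{AT}, \eqref{Bianchi} and the equality $[A,T_v]=T_{Av}$, valid whenever $A\cdot T=0$. In (d) we have $R(V_1,V_2)=0$ by (a), and then \eqref{Bianchi} gives $R(V_i,V_i)V_j=0$ for $i\neq j$.
\end{proof}

By (d), a Berger algebra $\fk$ on a Euclidean space splits:
\begin{equation}\label{deck}
V=\m\oplus H_1\oplus\dots\oplus H_l,\qquad \fk=\fk_1\oplus\dots\oplus\fk_l,\qquad \R(\fk)=\bigoplus_i\R(\fk_i),
\end{equation}
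where $\fk\m=0$ and the $\fk_i\subset\so(H_i)$ are non-zero irreducible Berger algebras. An endomorphism $A$ normalizing $\fk$ preserves each $H_i=\fk_iH_i$, because $ABX=[A,B]X+BAX\in H_i$ for $B\in\fk_i$, $X\in H_i$.

We use Berger's theorem in its algebraic form \cite{Berger,Al}, see also \cite[Chapter 10]{Besse}. An irreducible Berger algebra $\h$ on a Euclidean space $H$ either belongs to the list
\begin{equation}\label{list}
\so(n),\quad \fu(m),\quad \su(m),\quad \spp(m)\oplus\spp(1),\quad \spp(m),\quad \g_2,\quad \spin(7),
\end{equation}
or it is the holonomy algebra of a symmetric space and there is no non-zero linear map $D:H\to\R(\h)$ with $\cyc\,D_X(Y,Z)=0$. We regard $\su(2)\subset\so(4)$ as $\spp(m)$ with $m=1$.

\medskip

By a \emph{geometry} we mean a triple $(M,g,T)$, where $g$ is a Riemannian or Lorentzian metric and $T$ is a 3-form parallel with respect to $\nabla=\nabla^g+\frac12T$. We work near a point $o\in M$, put $V=T_oM$, and shrink $M$ whenever necessary. Let $\cC$ be the affine span of all tensors obtained by parallel transport of the curvature of $\nabla$ along curves ending at $o$. For dimension reasons $\cC$ is the same for all sufficiently small neighbourhoods of $o$, and we take $M$ to be such a neighbourhood. By the Ambrose--Singer theorem the images of the elements of $\cC$ span the holonomy algebra $\g$. Since $\cC\subset\R^T(\g)$, the pair $(\g,T)$ is a Berger pair. If it is decomposable, the geometry is locally a product of geometries \cite{CMS,EG}.

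Let $\fk$ be the span of the images of the differences of elements of $\cC$. These differences lie in $\R(\g)$, and $\cC$ is invariant under the holonomy group. Hence $\fk$ is a Berger algebra and an ideal of $\g$. We call it the \emph{variation ideal}. We say that the geometry has \emph{type} $(T,R,\fk)$ if $\fk$ is its variation ideal and $\cC\subset R+\R(\fk)$. In that case $\g=\fk+\im R$ and
\begin{equation}\label{model}
[\g,\fk]\subset\fk\subset\g,\qquad \g\cdot T=0,\qquad R\in\R^T(\g),\qquad \g\cdot R\subset\R(\fk).
\end{equation}
The type of a product is the sum of the types of the factors.

A triple $(T,R,\fk)$ on a Euclidean space will be called a \emph{model} if \eqref{model} holds for some subalgebra $\g$, and $\fk$ has the form \eqref{deck} with all $\fk_i$ from the list \eqref{list}. The space $\fk+\im R$ is then an ideal of $\g$, so it may be taken in place of $\g$.

\begin{lem}\label{LemModel}
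The type of a Riemannian geometry is a model.
\end{lem}

\begin{proof}
The second Bianchi identity and Lemma \ref{LemBasic}(b) give $\cyc\,(\nabla_XR)(Y,Z)=0$. The differences of the elements of $\cC$ span the same space as the parallel transports to $o$ of the tensors $\nabla_XR$. Hence for each $i$ some transport $D:V\to\R(\fk)$ of $\nabla R$ has a non-zero component $D^i:V\to\R(\fk_i)$. The cyclic identity for $X\perp H_i$ and $Y,Z\in H_i$ shows that $D^i_X=0$. Thus $D^i|_{H_i}\neq0$, and Berger's theorem applies.
\end{proof}

For a vector-valued 1-form $\theta$ and a skew-symmetric bilinear map $B$, let $B(\theta,\theta)$ be the 2-form $(U,U')\mapsto B(\theta U,\theta U')$. This convention also applies to Lie brackets. A geometry is locally given by a $V$-valued coframe $\theta$ and a connection form $\Gamma$, with values in the stabilizer of $T\in\wedge^3V$ in $\so(V)$, satisfying the first of the equations
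\begin{equation}\label{str}
d\theta+\Gamma\wedge\theta=T(\theta,\theta),\qquad d\Gamma+[\Gamma,\Gamma]=R(\theta,\theta).
\end{equation}
The second equation defines the curvature function $R$. Using radial parallel transport, we can arrange that $\Gamma$ takes values in $\g$ and $R$ takes values in $\cC$. Such a coframe is called \emph{adapted}.

Finally, if $R\in\R^T(\so(V))$ and $\im R$ annihilates $T$ and $R$, then a geometry of type $(T,R,0)$ exists. It is obtained by restricting the Maurer--Cartan form of Nomizu's Lie algebra $\im R\oplus V$ \cite{Nomizu} to the exponential image of a small ball in $V$.

\section{A construction: twists}\label{SecTwist}

The construction of this section extends the one in \cite[Section 5]{EG}, where the vectors $v_a$ below span a flat factor; see also \cite{Storm3,CMS}. The name is borrowed from the similar operation of Swann \cite{Swann}.

Let $\g\cdot T=0$ and $\R^T(\g)\neq\emptyset$. A \emph{twisting system} for $(\g,T)$ is a finite family of $\g$-invariant pairs $(v_a,\sigma_a)\in V\times\so(V)$ such that for all $a,b$
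\begin{equation}\label{system}
T(v_a,v_b)=0,\qquad \sigma_av_b=0,\qquad [\sigma_a,\sigma_b]=0,\qquad \sigma_a\cdot T=0.
\end{equation}
Let $\ft$ be the span of all $T_{v_a}$ and $\sigma_a$. By Lemma \ref{LemBasic}(c) it commutes with $\g$ and annihilates $T$. It also annihilates all $v_b$, hence commutes with all $T_{v_b}$. So $\ft$ is abelian. Put
$$\tilde T=T+\sum_av_a\wedge\sigma_a,\qquad
\Delta=\sum_a(\sigma_a\otimes T_{v_a}+T_{v_a}\otimes\sigma_a)+\sum_{a,b}\la v_a,v_b\ra\,\sigma_a\otimes\sigma_b,$$
where $(A\otimes B)(X,Y)=A(X,Y)B$. Both tensors are annihilated by $\g+\ft$. Substitute
$$\tilde T_e=T_e+\sum_a\big(\la v_a,e\ra\sigma_a-v_a\wedge\sigma_ae\big)$$
into the formula for $\Sigma_{\tilde T}$. The terms containing $v_a\wedge\sigma_ae$ sum to expressions linear in $\sigma_a\cdot T$, $\sigma_av_b$ and $[\sigma_a,\sigma_b]$, so they vanish. What remains is
$$\Sigma_{\tilde T}-\Sigma_T=\sum_a\sigma_a\wedge T_{v_a}+\frac12\sum_{a,b}\la v_a,v_b\ra\,\sigma_a\wedge\sigma_b,$$
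which is the cyclic sum of $\Delta$. Therefore
\begin{equation}\label{algtwist}
\R^T(\g)+\Delta\subset\R^{\tilde T}(\g+\ft).
\end{equation}

Now let $\g$ be the holonomy algebra of a geometry $(M,g,T)$. Then $v_a$ and $\sigma_a$ extend to parallel fields, and $d\sigma_a=\sigma_a\cdot T=0$ by \eqref{AT}. Choose 1-forms $\kappa_a$ vanishing at $o$ with $d\kappa_a=\sigma_a$. The \emph{twist} of $(M,g,T)$ is obtained by pulling back $g$ and $T+\sum_av_a\wedge\sigma_a$ by the automorphism $\mathrm{id}+\sum_a\kappa_a\otimes v_a$ of $TM$. Its metric is
$$\tilde g=g+2\sum_a\kappa_a\,v_a^\flat+\sum_{a,b}g(v_a,v_b)\,\kappa_a\kappa_b.$$

\begin{prop}\label{PropTwist}
The twist of a geometry of type $(T,R,\fk)$ is a geometry of type $(\tilde T,R+\Delta,\fk)$. For all real $t_a$ the family $(t_av_a,\sigma_a)$ is a twisting system for $(\g+\ft,\tilde T)$. Twists by such families, made with the same $\kappa_a$, compose by adding the coefficients $t_a$. In particular, the twist by $(-v_a,\sigma_a)$ restores the original geometry.
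\end{prop}

\begin{proof}
Let $\theta$ be an adapted coframe. The twist is given by $\tilde T$ and the coframe $\tilde\theta=\theta+\sum_a\kappa_av_a$. Put
$$\tilde\Gamma=\Gamma+\sum_a\big(\kappa_aT_{v_a}+\la v_a,\tilde\theta\ra\,\sigma_a\big).$$
This form takes values in $\g+\ft$, which annihilates $\tilde T$ and all $v_a$. By \eqref{system},
$$T(\tilde\theta,\tilde\theta)=T(\theta,\theta)+\sum_a\kappa_a\wedge T_{v_a}\theta,\qquad \sigma_a(\tilde\theta,\tilde\theta)=\sigma_a(\theta,\theta)=d\kappa_a.$$
Hence
$$d\tilde\theta+\tilde\Gamma\wedge\tilde\theta=T(\tilde\theta,\tilde\theta)+\sum_a\big(\sigma_a(\tilde\theta,\tilde\theta)v_a+\la v_a,\tilde\theta\ra\wedge\sigma_a\tilde\theta\big)=\tilde T(\tilde\theta,\tilde\theta),$$
and the twist is a geometry.

It follows that $d\la v_a,\tilde\theta\ra=\tilde T_{v_a}(\tilde\theta,\tilde\theta)$, where $\tilde T_{v_a}=T_{v_a}+\sum_b\la v_a,v_b\ra\sigma_b$. Since $\ft$ is central in $\g+\ft$ and $R(v_a,\cdot)=0$, the new curvature function is the old one plus $\Delta$. The parallel transports of $\Gamma$ and $\tilde\Gamma$ differ by elements of $\exp\ft$, which fix $\cC$ pointwise by Lemma \ref{LemBasic}(a). Thus $\tilde\cC=\cC+\Delta$. The remaining statements follow from $\tilde T_{v_a}\in\ft$ and the formulas for $\tilde\theta$ and $\tilde T$.
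\end{proof}

\begin{ex}
Let $N$ be K\"ahler with complex structure $J$. The twist of $(\Real,\pm dt^2)\times N$ by $(\partial_t,2J)$ is a Sasakian, respectively Lorentzian Sasakian, manifold.
\end{ex}

\section{A construction: quaternionic bundles}\label{SecBundle}

Let $H=H_1\oplus\dots\oplus H_r$, where $r\geq0$ and $H_j=\mathbb H^{m_j}$, $m_j\geq1$. Let $\fq_j\cong\spp(1)$ be the centralizer of $\spp(m_j)$ in $\so(H_j)$. Put $\fs=\bigoplus_j\spp(m_j)$ and $\fq=\bigoplus_j\fq_j$, and let $\mu=\sum_j\mu_j:\wedge^2H\to\fq$ be the orthogonal projection.

A Riemannian manifold with a Levi-Civita parallel $\mathrm{Sp}(m_j)\mathrm{Sp}(1)$-structure is called \emph{quaternion-K\"ahler with constant $\nu_j$} if the $\fq_j$-component of its curvature is $-\nu_j\mu_j$. For $m_j\geq2$ such a constant always exists. For $m_j=1$ the condition means that the metric is Einstein and half conformally flat. The constant is a fixed positive multiple of the scalar curvature, and $\nu_j=0$ is the locally hyperk\"ahler case \cite[Chapter 14]{Besse}.

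The algebraic data of the construction are the following:
\begin{itemize}
\item a Lie algebra $\fa$ with a non-degenerate invariant symmetric bilinear form $Q$;
\item a subalgebra $\fb\subset\fa$ such that $Q$ is positive definite on $\m=\fb^\perp$;
\item surjective homomorphisms $\rho_j:\fa\to\fq_j$ such that $\rho_i\rho_j^*=0$ for $i\neq j$.
\end{itemize}
Put $\rho=\sum_j\rho_j$. The adjoint map satisfies $[a,\rho^*z]=\rho^*[\rho a,z]$. Hence $\rho_j\rho_j^*$ commutes with $\ad\fq_j$, and it is a scalar $\nu_j$.

Let $N=N_1\times\dots\times N_r$ be any product of quaternion-K\"ahler manifolds with these constants. Let $\vartheta$ be an $H$-valued coframe of its structure, with Levi-Civita form $\beta_\fs+\beta_\fq$. Let $\alpha$ be an $\fa$-valued 1-form on $N$ such that
\begin{equation}\label{potential}
\rho\alpha=\beta_\fq,\qquad d\alpha+[\alpha,\alpha]=-\rho^*\mu(\vartheta,\vartheta).
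\end{equation}
Locally one can always take $\alpha=\sum_j\rho_j^*\eta_j$. Here $\eta_j=\beta_{\fq_j}/\nu_j$ if $\nu_j\neq0$. If $\nu_j=0$, we choose the coframe so that $\beta_{\fq_j}=0$ and let $\eta_j$ be a primitive of $-\mu_j(\vartheta,\vartheta)$.

Let $\mathsf A$ be the simply connected group of $\fa$, and let $F\subset\mathsf A$ be the exponential image of a small ball in $\m$. On $M=N\times F$, with the projection $s:M\to F$, put
$$\gamma=\Ad_{s^{-1}}\alpha+s^{-1}ds,\qquad \theta_H=\rho(s)^{-1}\vartheta,\qquad \theta=\theta_H+\gamma_\m.$$
Then $\theta$ is a coframe with values in $V=H\oplus\m$. Define $T\in\wedge^3\m\oplus(\m\wedge\fq)$ by
\begin{equation}\label{Tbundle}
T(u,v,w)=-Q([u,v],w),\qquad T_v|_H=-\rho v,\qquad u,v,w\in\m.
\end{equation}
We call $(M,\la\theta,\theta\ra,T)$ a \emph{quaternionic bundle}.

Let us check that it is a geometry. The pair $(\gamma,\theta_H)$ is a gauge transform of $(\alpha,\vartheta)$, so
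\begin{equation}\label{gamma}
d\gamma+[\gamma,\gamma]=-\rho^*\mu(\theta_H,\theta_H),\qquad d\theta_H+(\beta_\fs+\rho\gamma)\wedge\theta_H=0.
\end{equation}
Let $\fb$ act on $V$ by $\rho\oplus\ad$. Both $\fs$ and $\fb$ annihilate $T$. Put $\Gamma=\beta_\fs+\gamma_\fb$. For $X,Y\in H$ we have $T(X,Y)=-(\rho^*\mu(X,Y))_\m$. Hence the $\m$-component of the first equation in \eqref{gamma}, together with the second equation, says that $d\theta+\Gamma\wedge\theta=T(\theta,\theta)$. The $\fb$-component of the first equation says that the curvature of $\gamma_\fb$ is the constant tensor
\begin{equation}\label{Rbundle}
R^0(X+v,Y+w)=-\big(\rho^*\mu(X,Y)+[v,w]\big)_\fb,\qquad X,Y\in H,\quad v,w\in\m.
\end{equation}
Thus the curvature of $M$ is the sum of the $(\fs\oplus\fb)$-invariant tensor $R^0$ and of the $\fs$-component of the curvature of $N$, which lies in $\Sym^2\fs$. In particular, $M$ and $N$ have the same variation ideal.

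\begin{ex}
For $r=0$ we get the Riemannian geometries with parallel curvature, i.e., the local naturally reductive spaces in Kostant's description \cite{Kostant}. For $r=1$, $\fa=\spp(1)$ and $\fb=\fu(1)$ we get the nearly K\"ahler twistor spaces.
\end{ex}

\begin{prop}\label{PropBundle}
Let $(T,R,\fs)$ be a model on $V=H\oplus\m$. Suppose that $T\in\wedge^3\m\oplus(\m\wedge\fq)$, and that for each $j$ the endomorphisms $T_v|_{H_j}$, $v\in\m$, generate $\fq_j$. Then there are data $(\fa,Q,\fb,\rho)$ with the following properties.
\begin{itemize}
\item[(a)] A quaternionic bundle with these data has type $(T,R,\fs)$, provided that the variation ideal of its base is $\fs$.
\item[(b)] Each geometry of type $(T,R,\fs)$ is locally a quaternionic bundle with these data.
\end{itemize}
\end{prop}

\begin{proof}
The algebra $\g=\fs+\im R$ normalizes $\fs$, so $\g=\fs\oplus\fb$ with $\fb\subset\fq\oplus\so(\m)$. The $\fb$-component $R^0$ of $R$ is $\g$-invariant, and $\im R^0=\fb$. Since $\fs=[\fs,\fs]$ commutes with $\fb$, we have $R^0(\fs)=0$. Hence $R\in\Sym^2\fs\oplus\Sym^2\fb$, and $R^0$ restricts to an invertible symmetric endomorphism of $\fb$.

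Let $\fa=\fb\oplus\m$. For $X,Y$ both in $\m$ or both in $H$, put
$$\Phi(X,Y)=-R^0(X,Y)-T(X,Y)\in\fa.$$
Extend the bracket of $\fb$ by $[B,v]=Bv$ and $[v,w]=\Phi(v,w)$. The Jacobi identity follows from the $\fb$-invariance of $\Phi$, from \eqref{Bianchi} and from Lemma \ref{LemBasic}(b). Following \cite{Kostant}, let $Q$ be the orthogonal sum of $-\la(R^0)^{-1}\cdot,\cdot\ra$ on $\fb$ and $\la\cdot,\cdot\ra$ on $\m$. It is $\fb$-invariant, and
$$Q(B+v,\Phi(X,Y))=\la(B-T_v)X,Y\ra,\qquad B\in\fb,\quad v\in\m.$$
For $X,Y\in\m$ this shows that $Q$ is $\fa$-invariant. Define $\rho:\fa\to\fq$ by $\rho(B+v)=(B-T_v)|_H$. For $X,Y\in H$ the same equality gives $\Phi(X,Y)=\rho^*\mu(X,Y)$.

Let $Z\in H_j$, and let $X,Y$ lie both in $\m$ or both in $H_i$, $i\neq j$. Then $R(Y,Z)=R(Z,X)=0$, and \eqref{Bianchi} reads
$$\big(R(X,Y)-T_{T(X,Y)}\big)Z=-[T_X,T_Y]Z.$$
Taking the $\fq_j$-component, we get $\rho_j\Phi(X,Y)=[\rho_jX,\rho_jY]$ in the first case and $\rho_j\Phi(X,Y)=0$ in the second. So $\rho_j$ is a homomorphism, surjective by assumption, and $\rho_j\rho_i^*=0$. We have obtained data for which \eqref{Tbundle} and \eqref{Rbundle} are the given $T$ and $R^0$.

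The curvature of a quaternionic bundle with these data differs from $R$ by an $\fs$-valued tensor, and this tensor lies in $\R(\fs)$ by \eqref{Bianchi}. This proves (a).

To prove (b), take an adapted coframe $\theta=\theta_H+\theta_\m$ with connection form $\Gamma_\fs+\Gamma_\fb$, and put $\gamma=\Gamma_\fb+\theta_\m$. The $\fb$-component of the curvature function is the constant $R^0$. Reading the above computation backwards, we obtain \eqref{gamma} with $\Gamma_\fs$ in place of $\beta_\fs$. Hence the distribution $\ker\theta_H$ is integrable, and $\gamma$ satisfies the Maurer--Cartan equation on its leaves. The $\fs$-component of the curvature lies in $\Sym^2\fs$, so $\Gamma_\fs$ is flat on the leaves. After rotating $\theta_H$ by a function with values in $\exp\fs$, we may assume that $\Gamma_\fs$ vanishes on them.

Let $N$ be a transversal through $o$, and let $\pi:M\to N$ be the projection along the leaves. There is a smooth map $s:M\to\mathsf A$ with $s|_N=e$ and $s^{-1}ds=\gamma$ on the leaves. The forms
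$$\alpha=\Ad_s\gamma-ds\,s^{-1},\qquad \vartheta=\rho(s)\theta_H$$
again satisfy \eqref{gamma}, and they vanish on the vectors tangent to the leaves. By \eqref{gamma} so do their differentials. Thus $\alpha$ and $\vartheta$ are pulled back from $N$.

On $N$ the Levi-Civita form of $\vartheta$ is $\Gamma_\fs+\rho\alpha$, and the $\fq$-component of its curvature is $-\rho\rho^*\mu=-\sum_j\nu_j\mu_j$. By the de Rham theorem $N$ is locally a product of quaternion-K\"ahler manifolds with constants $\nu_j$, and $\alpha$ satisfies \eqref{potential}. Near $o$ write $s=s'b$ with $s'\in F$ and $b\in\exp\fb$. The map $(\pi,s'):M\to N\times F$ pulls back the coframe of the quaternionic bundle to $b\cdot\theta$. Since $b$ preserves the scalar product and $T$, this map is a local isomorphism.
\end{proof}

\section{Riemannian case}\label{SecRiem}

\begin{theorem}\label{ThRiem}
Each Riemannian geometry is locally a twist of a product $M_0\times M_1\times\dots\times M_k$ with the following properties.
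\begin{itemize}
\item $M_0$ is a quaternionic bundle, possibly a point.
\item Each $M_i$, $i\geq1$, is an irreducible manifold with zero torsion, a $3$-manifold whose torsion is a constant multiple of the volume form, a strictly nearly K\"ahler $6$-manifold, or a nearly parallel $G_2$-manifold. The last two carry their canonical connections.
\item The twisting system consists of pairs $(w_i,J_i)$, where the $J_i$ are K\"ahler structures on distinct factors with zero torsion, and the $w_i$ are parallel vector fields on $M_0$ with $T(w_i,w_j)=0$.
\end{itemize}
\end{theorem}

The proof uses two algebraic lemmas. The first one holds in both signatures; its first assertion is a variant of an argument from \cite[Section 3]{CMS}.

\begin{lem}\label{LemIdeal}
Let $\g\cdot T=0$ and $\R^T(\g)\neq\emptyset$. Let $H\subset V$ be a Euclidean subspace, and let $\h\subset\so(H)$ be an ideal of $\g$ from the list \eqref{list}. Then for each $v\in H^\perp$ the endomorphism $T_v$ preserves $H$, and $T_v|_H$ commutes with $\h$. If $T^H\neq0$, then $\h$ is $\so(3)$, $\su(3)$ or $\g_2$, it is the stabilizer of $T^H$ in $\so(H)$, and $T_v|_H=0$ for all $v\in H^\perp$.
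\end{lem}

\begin{proof}
The algebra $\h$ has no invariants in $H\otimes\wedge^2H^\perp$, and $[\h,T_v]=T_{\h v}=0$. This gives the first assertion. Among the algebras \eqref{list}, only $\so(3)$, $\su(3)$ and $\g_2$ annihilate non-zero 3-forms, and each of them is the full stabilizer of any such form. Since $\g$ preserves $H=\h V$, the identities \eqref{Bianchi} and \eqref{AT} give $(T_v|_H)\cdot T^H=0$. So if $T^H\neq0$, then $T_v|_H$ lies in the centre of $\h$, which is zero.
\end{proof}

Let $(T,R,\fk)$ be a model, with the decomposition \eqref{deck}. By Lemma \ref{LemIdeal}, no component of $T$ has exactly one argument in some $H_i$. Therefore
$$T=T^\m+\sum_i(T^{H_i}+\varphi_i),\qquad \varphi_i\in\m\otimes\mathfrak z_i,$$
where $\mathfrak z_i$ is the centralizer of $\fk_i$ in $\so(H_i)$, and $T^{H_i}=0$ whenever $\varphi_i\neq0$. The centralizer is $\spp(1)$ if $\fk_i=\spp(m)$. Otherwise it is zero or spanned by a complex structure.

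Call an index $i$ \emph{quaternionic} if $\varphi_i$ has rank at least $2$. Then $\fk_i=\spp(m_i)$, and the endomorphisms $T_v|_{H_i}$, $v\in\m$, generate $\mathfrak z_i$. Call $i$ \emph{K\"ahler} if $\varphi_i$ has rank $1$. Then $\varphi_i=w_i\wedge J_i$, where $0\neq w_i\in\m$ and $J_i$ is a complex structure on $H_i$. Let $V_0$ be the sum of $\m$ and of the $H_i$ with quaternionic $i$, and let $\fs$ be the sum of the corresponding $\fk_i$.

\begin{lem}\label{LemSplit}
\begin{itemize}
\item[(a)] If $A\in\so(V)$ preserves each $H_i$ and annihilates $T$, then it annihilates all $w_i$ and $J_i$.
\item[(b)] The pairs $(-w_i,J_i)$ form a twisting system for $(\g,T)$. The twisted triple $(\tilde T,R+\Delta,\fk)$ is the sum of a model $(T^{V_0},R_0,\fs)$ as in Proposition \ref{PropBundle} and of models $(T^{H_i},R_i,\fk_i)$, one for each non-quaternionic $i$.
\end{itemize}
\end{lem}

\begin{proof}
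In (a) we have $0=A\cdot\varphi_i=Aw_i\wedge J_i+w_i\wedge[A,J_i]$. Since $Aw_i\perp w_i$, both summands vanish.

By (a), the algebra $\g$ annihilates all $w_i$ and $J_i$. By Lemma \ref{LemBasic}(c), statement (a) then applies to $A=T_{w_j}$, and so $T(w_j,w_i)=0$. The only component of $T$ involving a K\"ahler summand $H_i$ is $w_i\wedge J_i$, hence $J_i\cdot T=0$. The other conditions in \eqref{system} are clear.

The form $\tilde T$ is the sum of $T^{V_0}$ and of the $T^{H_i}$. The algebra $\g+\ft$ normalizes $\fk$, so it preserves $\m$ and all $H_i$. By \eqref{algtwist} and Lemma \ref{LemBasic}(a), the twisted triple satisfies \eqref{model} for $\g+\ft$. It splits by Lemma \ref{LemBasic}(d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThRiem}]
By Lemma \ref{LemModel} the type of the geometry is a model. Twist the geometry by the system $(-w_i,J_i)$. By Proposition \ref{PropTwist} and Lemma \ref{LemSplit} the result is locally a product of geometries of types $(T^{V_0},R_0,\fs)$ and $(T^{H_i},R_i,\fk_i)$. The first factor is a quaternionic bundle by Proposition~\ref{PropBundle}.

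If $T^{H_i}=0$, the corresponding factor has zero torsion and irreducible holonomy. Otherwise the stabilizer of its torsion is $\so(3)$, $\su(3)$ or $\g_2$. A geometry of dimension $6$ with stabilizer $\su(3)$ is strictly nearly K\"ahler, and one of dimension $7$ with stabilizer $\g_2$ is nearly parallel \cite[Section 2]{MS24}. The twist by $(w_i,J_i)$ restores the original geometry.
\end{proof}

\section{Lorentzian case}\label{SecLor}

\begin{theorem}\label{ThLor}
Each Lorentzian geometry is locally a twist of a product $B\times M'$, where $(M',g',T')$ is a Riemannian geometry, and the Lorentzian geometry $B$ and the twisting system are as in one of the following cases.
\begin{itemize}
\item[1.] $B=(\Real,-dt^2)$, and the system is $(\partial_t,\lambda)$.
\item[2.] $B$ is a surface, and the system is $(v,\vol_B)$.
\item[3.] $B$ has zero torsion, or $\dim B=3$ and its torsion is $c\vol_B$, $c\in\Real$. The system is empty.
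\item[4.] $\dim B=3$, the torsion is $c\vol_B$ with $c\neq0$, and $B$ has a parallel isotropic vector field $p$. The system is $(p,\lambda)$.
\item[5.] $B$ has a parallel isotropic vector field $p$ and torsion $p\wedge\omega$, where $\omega$ is a parallel bivector of the screen bundle $p^\perp/\la p\ra$. The system consists of $(p,\lambda)$ and of pairs $(v_a,p\wedge X_a)$, where the $X_a$ are parallel sections of the screen bundle.
\end{itemize}
Here $v$, $v_a$ are parallel vector fields and $\lambda$ is a parallel $2$-form on $M'$, subject to
$$\lambda\cdot T'=0,\qquad \lambda v_a=0,\qquad T'(v_a,v_b)=0.$$
Conversely, all such data define Lorentzian geometries.
\end{theorem}

The theorem follows from the next algebraic statement. The possible shapes of $T$ were found in \cite{EG}. We give a full proof, because we need the statement for arbitrary Berger pairs, and because the decomposition has to be adjusted to obtain \eqref{system}.

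For a Minkowski space $L$ of dimension at least $2$ we write $L=\Real p\oplus S\oplus\Real q$, where $p,q$ are isotropic, $\la p,q\ra=1$ and $S=\{p,q\}^\perp$. If $A$ preserves $L$ and $\Real p$, let $A_S$ be the $\so(S)$-component of $A|_L$. For an algebra $\g$ of such endomorphisms put
$$\h=\{A_S\mid A\in\g\},\qquad S_1=\h S,\qquad S_0=S\cap S_1^\perp.$$

\begin{prop}\label{PropLor}
Let $(\g,T)$ be a Berger pair on a Minkowski space $V$. There are a $\g$-invariant orthogonal decomposition $V=L\oplus E$ with $E$ Euclidean and a twisting system $(v_a,\sigma_a)$ for $(\g,T)$ such that
$$T=T^L+T^E+\sum_av_a\wedge\sigma_a$$
and one of the following holds, where $\lambda\in\so(E)$.
\begin{itemize}
\item[1.] $L=\Real e$, and the system is $(e,\lambda)$.
\item[2.] $\dim L=2$, and the system is $(v,p\wedge q)$ with $v\in E$.
\item[3.] $\dim L\geq3$, the algebra $\g|_L$ is weakly irreducible and annihilates no isotropic vector, and the system is empty. If $\dim L>3$, then $T^L=0$.
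\item[4.] $\dim L=3$, $\g p=0$, $T^L\neq0$, and the system is $(p,\lambda)$.
\item[5.] $\g p=0$, $p\wedge S_1\subset\g$, and $T^L=p\wedge\omega$ with $\omega\in\wedge^2S$. The system consists of $(p,\lambda)$ and of pairs $(v_a,p\wedge X_a)$ with $v_a\in E$, $X_a\in S_0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $L$ be minimal among the non-degenerate $\g$-invariant subspaces containing a time-like vector, and let $E=L^\perp$. Then $\g|_L$ is weakly irreducible, i.e., it preserves no proper non-degenerate subspace. The algebra $\g$ annihilates the component of $T$ in each space $\wedge^jL\otimes\wedge^{3-j}E$. The stabilizer of $T$ is an algebraic Lie algebra, so it contains the nilpotent and the hyperbolic parts of its elements.

If $L=\Real e$, then $T=e\wedge\lambda+T^E$, where $\lambda$ is a multiple of $T_e$. Lemma \ref{LemBasic}(c) gives case~1. If $\dim L=2$, then $p\wedge q$ is the hyperbolic part of an element of $\g$. So it annihilates $T$, whence $T=v\wedge p\wedge q+T^E$. This is case~2.

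Let $\dim L\geq3$. By the classification of weakly irreducible subalgebras \cite{BBI}, recalled in \cite[Section 3]{EG}, there are two possibilities for a suitable $p$:
\begin{itemize}
\item[(i)] $\g|_L$ contains $p\wedge S$ and an element $p\wedge q+A$ with $A\in\so(S)$;
\item[(ii)] $\g p=0$, and $\g|_L\subset\h\ltimes p\wedge S$ contains $p\wedge S_1$ and projects onto $p\wedge S$.
\end{itemize}
In (i) each $p\wedge X$ with $X\in S$ is the nilpotent part of an element of $\g$. In (ii) this is true for $X\in S_1$ and for $X\in S_0$. So in both cases $p\wedge S$ annihilates $T$.

Consider a multivector $p\wedge q\wedge a_1+p\wedge a_2+q\wedge a_3+a_4$ with $a_i\in\wedge S$. It is annihilated by $p\wedge X$ if and only if
$$X\wedge a_3=0,\qquad \iota_Xa_3=0,\qquad X\wedge a_1=\iota_Xa_4.$$
The two sides of the last equation are orthogonal, so both vanish. If this holds for all $X\in S$, then $a_3=0$, $a_4$ is a scalar, and $a_1$ has top degree. Consequently,
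$$T=c\vol_L+p\wedge\zeta+T^E,\qquad \zeta=\omega+\xi+\lambda\in\wedge^2S\oplus(S\wedge E)\oplus\wedge^2E,$$
where $c=0$ unless $\dim L=3$. In (i) the hyperbolic element $p\wedge q$ also annihilates $T$. Then $\zeta=0$, which is case~3. From now on we assume (ii).

\emph{Let $c\neq0$.} Then $S=\Real e$, $\vol_L=p\wedge e\wedge q$, and $\xi=e\wedge v$ with $\g v=0$. The isometry $\exp(p\wedge v/c)$ commutes with $\g$, fixes $p$ and $e$, and sends $q$ to $q+v/c$ modulo $p$. It changes the vectors of $E$ by multiples of $p$. Replacing $L$ and $E$ by their images, we achieve $\xi=0$. For $X,Y,Z\in E$, the identities \eqref{AT} and \eqref{Bianchi} give
\begin{equation}\label{lambdaT}
(\lambda\cdot T^E)(X,Y,Z)=\Sigma_T(X,Y,Z,q)=0.
\end{equation}
Hence $\lambda\cdot T=0$, and we are in case~4.

\emph{Let $c=0$.} The algebra $\g|_L/(\g\cap\so(L))$ is a quotient of $\g|_E\subset\so(E)$, so its abelian ideals are central. Since $p\wedge S_1=[\g|_L,p\wedge S_1]$ is abelian, its image in this algebra is zero. Thus $p\wedge S_1\subset\g$.

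We now move the subspace $\{Y\in E\mid\g Y=0,\ T^E_Y=0\}$ from $E$ to $S$. This does not change $\h$, $S_1$ or the form $T=p\wedge\zeta+T^E$. We decompose $\zeta=\omega+\xi+\lambda$ with respect to the new $S$ and $E$. Then \eqref{lambdaT} holds as before. The invariance of $p\wedge\xi$ means that
\begin{equation}\label{equiv}
A\xi X=\xi A_SX,\qquad A\in\g,\quad X\in S.
\end{equation}

We claim that $\g$ annihilates $\xi S\subset E$ and that $T^E(\xi S,\xi S)=0$. For $X\in S$ we have $T_X=-p\wedge\zeta X$, so
$$\Sigma_T(\cdot,\cdot,\cdot,X)=T_X\cdot T=p\wedge T^E_{\xi X}.$$
In particular, $\Sigma_T$ vanishes when two of its arguments lie in $S$. Let $R\in\R^T(\g)$. By Lemma \ref{LemBasic}(a), $R(p,\cdot)=0$ and $R(L,E)=0$. For $U,U'\in L$ and $Y,Z\in E$, the Bianchi identity therefore gives
$$\la R(U,U')Y,Z\ra=\la R(Y,Z)U,U'\ra=\Sigma_T(U,U',Y,Z).$$
Hence, for $X,X'\in S$ and $Y,Z\in E$,
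$$R(X,X')|_E=0,\qquad R(Y,Z)_S=0,\qquad R(q,X)|_E=T^E_{\xi X}.$$
So $R(X,X')$ annihilates $\xi S$, and by \eqref{equiv} so does $R(Y,Z)$.

Put $P(X)=R(q,X)_S$. By \eqref{equiv}, $\xi P(X)X'=T^E(\xi X,\xi X')$. Let $S'$ be the orthogonal complement of $\ker\xi|_S$ in $S$. It is $\h$-invariant, and $\xi$ is injective on it. So $\la P(X)X',X''\ra$ is a 3-form on $S'$. By the symmetry of $R$ its cyclic sum is $-\Sigma_T(X,X',X'',q)=0$. Hence $P(S')S'=0$, i.e., $T^E(\xi S,\xi S)=0$. Thus $R(q,X)$ annihilates $\xi S$ as well. Since $(\g,T)$ is a Berger pair, the claim follows.

Let $X_a$ be an orthonormal basis of $S'$ and put $v_a=\xi X_a$. Then $p\wedge\xi=\sum_av_a\wedge(p\wedge X_a)$, and $X_a\in S_0$ by \eqref{equiv}. The endomorphism $\lambda$ is $\g$-invariant, so it commutes with $R(q,X_a)|_E=T^E_{v_a}$. By \eqref{lambdaT} this means $T^E_{\lambda v_a}=0$. Also $\g\lambda v_a=0$, so our choice of $E$ gives $\lambda v_a=0$. It follows that $\lambda\cdot T=0$ and $T(v_a,v_b)=0$. The other conditions in \eqref{system} are immediate, and we are in case~5.
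\end{proof}

The algebra $\ft$ of this system is spanned by the $\sigma_a$ and the $(T^L+T^E)_{v_a}$. In every case these endomorphisms preserve $L$ and $E$.

\begin{proof}[Proof of Theorem \ref{ThLor}]
Apply Proposition \ref{PropLor} to the holonomy algebra and the torsion, and twist by $(-v_a,\sigma_a)$. The new torsion is $T^L+T^E$, and the new holonomy algebra lies in $\g+\ft$, which preserves $L$ and $E$. So the twist is locally a product $B\times M'$. The tensors $v_a$ and $\sigma_a$ are parallel on it, and the twist by $(v_a,\sigma_a)$ restores the original geometry. Conversely, the data listed in the theorem satisfy \eqref{system} on $B\times M'$, and Proposition \ref{PropTwist} applies.
\end{proof}

\begin{rem}\label{RemLC}
If the torsion is $c\vol$ in dimension $3$, or $p\wedge\omega$, then $\Sigma_T=0$. By \eqref{AT}, such a form is $\nabla$-parallel if and only if it is $\nabla^g$-parallel. In case~5 the same holds for $p$, since $T_p=0$; cf.\ \cite[Section 3]{EG}. In that case write $p^\flat=du$, $p\wedge X_a=du\wedge dx_a$ and $\lambda=d\kappa$. The twisted metric is then
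$$g_B+g'+2\,du\Big(\kappa-\sum_ax_av_a^\flat\Big)+\Big|\sum_ax_av_a\Big|^2du^2.$$
\end{rem}

\section{Summary}\label{SecSum}

Theorems \ref{ThRiem} and \ref{ThLor} combine into the following classification.

\begin{theorem}\label{ThMain}
Let $(M,g)$ be a Riemannian or Lorentzian manifold with a $3$-form $T$. The connection $\nabla^g+\frac12T$ has parallel torsion if and only if near each point $(M,g,T)$ is isomorphic to a twist of a product of geometries from the following list, with at most one Lorentzian factor:
\begin{itemize}
\item[(a)] Riemannian or Lorentzian manifolds with zero torsion;
\item[(b)] Riemannian or Lorentzian $3$-manifolds with torsion $c\vol$, $c\in\Real$;
\item[(c)] Lorentzian manifolds with torsion $p\wedge\omega$, where the isotropic vector field $p$ and the bivector $\omega$ of the screen bundle are Levi-Civita parallel;
\item[(d)] strictly nearly K\"ahler $6$-manifolds and nearly parallel $G_2$-manifolds;
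\item[(e)] quaternionic bundles, including the Riemannian local naturally reductive spaces.
\end{itemize}
\end{theorem}

\begin{proof}
A twist of such a product is a geometry by Proposition \ref{PropTwist}. In view of Theorems \ref{ThRiem}, \ref{ThLor} and Remark \ref{RemLC}, it remains to show that in the Lorentzian case the two twists can be replaced by one.

On $B\times M'$ we have the system of Theorem \ref{ThLor}, which produces $M$. We also have the system $(-w_i,J_i)$ of $M'$, which produces a product of geometries from the list. Let $v$ be any parallel vector field on $M'$. It is annihilated by the variation ideal of $M'$, so $J_iv=0$. The endomorphisms $T'_v$ and $\lambda$ commute with the holonomy algebra of $M'$ and annihilate $T'$. By Lemma \ref{LemSplit}(a) they annihilate all $w_i$ and $J_i$. Hence the union of the two systems satisfies \eqref{system}. By Proposition \ref{PropTwist}, the two geometries that they produce are twists of each other.
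\end{proof}

The vectors of a twisting system remain parallel after the twist. This gives a splitting theorem of de Rham type.

\begin{cor}
If a Riemannian or Lorentzian geometry has no non-zero $\nabla$-parallel vector field in any neighbourhood of a point, then near that point it is a product of geometries from the list {\rm(a)--(e)}.
\end{cor}

\section{Realization of the holonomy algebras}\label{SecReal}

\begin{theorem}\label{ThReal}
Let $V$ be a Euclidean or Minkowski space, $\g\subset\so(V)$ a subalgebra, and $T\in\wedge^3V$. A geometry with holonomy algebra $\g$ and torsion $T$ exists if and only if $(\g,T)$ is a Berger pair.
\end{theorem}

For $T=0$ this is known: see \cite{Besse,Bryant} for the Riemannian and \cite{Leistner,Galaev} for the Lorentzian signature. We also use the following known local existence result \cite{Calabi,Pedersen,GL,LeBrun}, see also \cite{Besse}. For each value of the scalar curvature there are
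\begin{itemize}
\item K\"ahler--Einstein metrics in each complex dimension $m\geq2$ whose holonomy algebra contains $\su(m)$, and
\item quaternion-K\"ahler metrics in each dimension $4m\geq4$ whose holonomy algebra contains $\spp(m)$,
\end{itemize}
which are not locally symmetric. These metrics are analytic. The curvature of such a metric differs from that of the complex, respectively quaternionic, space form of the same scalar curvature by an element of $\R(\su(m))$, respectively $\R(\spp(m))$. As these algebras are simple, the variation ideal is $\su(m)$, respectively $\spp(m)$.

\begin{lem}\label{LemRealE}
Let $(T,R,\fk)$ be a model such that $\fk+\im R$ annihilates $R$, each $\fk_i$ is $\su(m)$ or $\spp(m)$, and all $T^{H_i}$ vanish. Then there exists a geometry of type $(T,R,\fk)$.
\end{lem}

\begin{proof}
We realize the summands given by Lemma \ref{LemSplit}(b), applied with $\g=\fk+\im R$. The summand on $V_0$ is realized by Proposition \ref{PropBundle}(a), with the above quaternion-K\"ahler metrics as factors of the base.

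Consider a summand $(0,R_i,\fk_i)$. The tensor $R_i$ is annihilated by $\g+\ft$, which contains $\fk_i$ and $\im R_i$. So $R_i$ is the curvature tensor of a symmetric space whose isotropy group is transitive on the unit sphere. This space is flat or has rank one. In the latter case $\fk_i$ is an ideal of its holonomy algebra, so the space is a complex space form with $\fk_i=\su(m)$, $m\geq2$, or a quaternionic one with $\fk_i=\spp(m)$, $m\geq1$. In all cases one of the above metrics has type $(0,R_i,\fk_i)$.

The product of these geometries has type $(\tilde T,R+\Delta,\fk)$, and its holonomy algebra lies in $\g+\ft$. Its twist by $(w_i,J_i)$ has type $(T,R,\fk)$.
\end{proof}

The next lemma adapts the metrics of \cite{Galaev} to the presence of torsion.

\begin{lem}\label{LemRealL}
Let $L=\Real p\oplus S\oplus\Real q$, let $\h\subset\so(S)$ be a subalgebra annihilating $\omega\in\wedge^2S$, and put $\fp=\h\ltimes p\wedge S$, $S_1=\h S$. Let $\fl$ be a Berger algebra with $p\wedge S_1\subset\fl\subset\fp$. Let $R\in\R(\fp)$, and suppose that the coset $R+\R(\fl)$ is invariant under $\exp\fp$. Then there exists a geometry of type $(p\wedge\omega,R,\fl)$.
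\end{lem}

\begin{proof}
For $W\in\R(\fp)$ and $X,Y\in S$ we have $W(p,\cdot)=0$ and
$$\big((p\wedge Y)\cdot W\big)(X,q)\equiv-W(X,Y)\mod p\wedge S_1.$$
Hence $W(S,S)\subset\fl$ for all $W$ in the coset. For $Y\in S_1$ the tensor $(p\wedge Y)\otimes(p\wedge Y)$ lies in $\R(\fl)$. So the same congruence shows that $\fl$ is spanned by the elements $W(X,q)$ with $W\in\R(\fl)$ and $X\in S$.

Choose a polynomial curve $R_u$ whose affine span is the coset, and write
$$R_u(X,q)=P_u(X)+p\wedge K_uX,\qquad P_u(X)\in\h.$$
Then $K_u$ is symmetric and $\cyc\,\la P_u(X)Y,Z\ra=0$. In the coordinates $(z,y,u)\in\Real\times S\times\Real$ put
$$\beta=(P_u(y)-\omega)\,dy+\Big(\frac23\dot P_u(y)y+K_uy\Big)du,\qquad \Gamma=P_u(y)\,du+p\wedge\beta.$$
The cyclic identity gives $d_y\la P_u(y)y,dy\ra=3P_u(y)(dy,dy)$, and likewise for $\dot P_u$. It follows that the 2-form
$$\la\beta\wedge dy\ra=2(P_u(y)-\omega)(dy,dy)+du\wedge\Big\la\frac23\dot P_u(y)y+K_uy,dy\Big\ra$$
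is closed. Choose a 1-form $\tau$ in the variables $y,u$ with $d\tau=\la\beta\wedge dy\ra+\omega(dy,dy)$, and put
$$\theta=(dz+\tau)p+dy+du\,q.$$
Then
$$d\theta+\Gamma\wedge\theta=du\wedge\omega\,dy+\omega(dy,dy)\,p=(p\wedge\omega)(\theta,\theta),$$
and $\fp$ annihilates $p\wedge\omega$. So we have a geometry. Its curvature form is
$$P_u(dy)\wedge du+p\wedge\big(d\beta+du\wedge P_u(y)\beta\big).$$
Thus the curvature function $R'$ satisfies $R'(X,q)\equiv R_u(X,q)$ and $R'(X,Y)\equiv0$ modulo $p\wedge S_1$, and the first congruence is an equality at $y=0$. Since $\Sigma_{p\wedge\omega}=0$, we get $R'-R_u\in\R(\fl)$. The invariance of the coset now gives $\cC\subset R+\R(\fl)$.

The form $\Gamma$ restricts to zero on the $u$-axis. So the variation ideal contains all elements $(R_u-R_0)(X,q)$ with $u$ near $0$, and these span $\fl$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThReal}]
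The necessity was recalled in Section \ref{SecPrel}. Let $(\g,T)$ be a Berger pair. By Lemma \ref{LemBasic}(d) a decomposable Berger pair is a sum of Berger pairs, so we may assume that $(\g,T)$ is indecomposable. We may also assume that $T\neq0$. In the Lorentzian case apply Proposition \ref{PropLor}. In the Euclidean case put $L=0$, $E=V$, and take the empty system.

\emph{Step 1: case 3 of Proposition \ref{PropLor}.} Here $V=L$ has dimension $3$, and $\g$ is $\so(1,2)$ or its two-dimensional subalgebra. The first is realized with the parallel curvature $R(X,Y)=X\wedge Y$. For the second, note that the bracket $-T$ makes $V$ a Lie algebra isomorphic to $\mathfrak{sl}(2,\Real)$. It has a basis with $[h,e]=2e$, $[h,f]=-2f$, $[e,f]=h$ such that $\g$ is spanned by $\ad h$ and $\ad e$. In coordinates $x,z,u$ consider the forms
$$\gamma=(dx+z\,du)h+du\,e,\qquad \gamma'=(dz+2x\,du)e+du\,f.$$
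Both have the curvature $dz\wedge du\,h+2\,dx\wedge du\,e$. Hence the coframe $\theta=\gamma'-\gamma$ and the form $\Gamma=\ad\gamma$ satisfy \eqref{str}, and the holonomy algebra is $\g$. From now on we exclude case~3.

\emph{Step 2: the torsion-free part of $\g$.} Let $\underline\g$ be the ideal spanned by the images of the elements of $\R(\g)$. Then $\g=\underline\g+\im R$ for each $R\in\R^T(\g)$. By Lemma \ref{LemBasic}(d),
$$\underline\g=\underline\g_L\oplus\h_1\oplus\dots\oplus\h_l,$$
where $\underline\g_L\subset\so(L)$, and the $\h_i\subset\so(H_i)$ are irreducible Berger algebras on orthogonal subspaces $H_i\subset E$. All summands are ideals of $\g$.

Suppose that some $\h_i$ is $\g_2$, or $\spin(7)$, or $\su(3)$ with $T^{H_i}\neq0$. By Lemma \ref{LemIdeal} and indecomposability, $V=H_i$. Since $T\neq0$, the algebra $\g$ is $\su(3)$ or $\g_2$, and the pair is realized by a rescaling of $G_2/\mathrm{SU}(3)$ or $\mathrm{Spin}(7)/G_2$.

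Otherwise, let $\fk$ be the sum of those $\h_i$ that are $\su(m)$ or $\spp(m)$. For these we have $T^{H_i}=0$. Put $\fl=\underline\g_L$ in case~5 and $\fl=0$ in the other cases. Let $\fk'$ be the sum of the remaining summands, so that $\underline\g=\fl\oplus\fk\oplus\fk'$.

Each summand of $\fk'$ acting in $E$ is the holonomy algebra of an irreducible symmetric space, whose curvature operator is definite on this algebra. This operator is $\g$-invariant by Lemma \ref{LemBasic}(a), because $\g$ is the sum of $\h_i$ and of its centralizer in $\g$. In cases 2 and 4 the algebra $(\g+\ft)|_L$ is spanned by a decomposable bivector $b$, and $b\otimes b\in\R(\Real b)$. Hence there is a $\g$-invariant $W\in\R(\fk')$ which is positive definite as an element of $\Sym^2\fk'$.

\emph{Step 3: the choice of the curvature.} Let $\Delta$ be the tensor associated with the system $(-v_a,\sigma_a)$. By \eqref{algtwist} and Lemma \ref{LemBasic}(d), each $R\in\R^T(\g)$ satisfies
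$$R+\Delta=R_L+R_E,\qquad R_L\in\R^{T^L}(\so(L)),\quad R_E\in\R^{T^E}(\so(E)),$$
and both summands take values in $\g+\ft$. The tensors $R_E$ obtained in this way form an affine subspace invariant under $\exp\g$. Choose $R$ so that $R_E$ has the least norm. Then $R_E$ is $\g$-invariant, and this remains true for $R+tW$, $t\in\Real$.

We claim that for all but finitely many $t$
\begin{equation}\label{span}
\g=\fl+\fk+\im(R+tW).
\end{equation}
This is a maximal rank condition, polynomial in $t$, so it suffices to check it for $t=\sqrt{-1}$ after complexification. Regard $R$ and $W$ as real symmetric forms on $\g^*$, and let $f\in\g^*\otimes\mathbb C$ vanish on the right-hand side of \eqref{span}. Then $R(f,\bar f)+\sqrt{-1}\,W(f,\bar f)=0$, so $W(f,\bar f)=0$. Hence $f$ vanishes on $\fk'=\im W$, and therefore also on $\im R$. So $f=0$, and the claim follows. Replacing $R$ by $R+tW$, we may assume that $\g=\fl+\fk+\im R$.

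\emph{Step 4: the construction.} The tensor $R_E$ is annihilated by $\g+\ft$. By Lemma \ref{LemRealE} there is a geometry of type $(T^E,R_E,\fk)$.

There is also a geometry of type $(T^L,R_L,\fl)$. In cases 1, 2 and 4 the space $\im R_L$ has dimension at most one and annihilates $T^L$ and $R_L$, so Nomizu's construction applies. In case~5 we use Lemma \ref{LemRealL}. Indeed, $R_L\in\R(\fp)$, and $p\wedge S_1\subset\fl$ because $p\wedge S_1$ is a Berger subalgebra of $\g$. The coset $R_L+\R(\fl)$ is the set of $L$-components of $\R^T(\g)+\Delta$, so it is invariant under $\exp\g$. Moreover, $\fp=\g|_L+p\wedge S_0$, and $p\wedge S_0$ is central in $\fp$, so it acts trivially on $\R(\fp)$.

The product of the two geometries has type $(T^L+T^E,R+\Delta,\fl\oplus\fk)$, and its holonomy algebra lies in $\g+\ft$. By Proposition \ref{PropTwist}, its twist by $(v_a,\sigma_a)$ has type $(T,R,\fl\oplus\fk)$. The holonomy algebra of this geometry is $\fl+\fk+\im R=\g$.
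\end{proof}

\end{document}
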